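\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Undecidable geography for nonorientable surfaces in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a knot in $S^3$ bounds a locally flat nonorientable surface in $B^4$ with prescribed first Betti number and normal Euler number. Thus the topological geography problem for nonorientable surfaces has no algorithmic solution. The obstruction is a nonabelian Casson--Gordon inequality for definite topological $4$-manifolds with first homology of odd order. We obtain it by counting flat $U(n)$ connections modulo $2$.
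\end{abstract}

\maketitle

\section{Introduction}

This paper shows that one cannot compute which nonorientable surfaces a knot bounds in the topological $4$-ball.

\begin{thm}\label{thm:main}
There is no algorithm which, given a diagram of a knot $K\subset S^3$ and integers $h$ and $e$, decides whether $K$ bounds a locally flat nonorientable surface in $B^4$ with first Betti number $h$ and normal Euler number $e$.
\end{thm}

We call such a surface an \emph{$(h,e)$-surface} for $K$. For the unknot, the pairs $(h,e)$ that occur are given by Massey's proof of Whitney's conjecture \cite{Massey}. Allen formulated the problem for general knots and studied it in the smooth category.

\begin{problem}[Geography problem, \cite{Allen}]\label{prob}
Given a knot $K$, determine the pairs $(h,e)$ for which $K$ has an $(h,e)$-surface.
\end{problem}

The least $h$ that occurs is the nonorientable $4$-genus of $K$. Smoothly, Heegaard Floer homology gives strong restrictions on $(h,e)$ \cite{Batson,Allen}. The classical locally flat restrictions come from the signature \cite{GL78}, the Arf invariant, and the linking form of the double branched cover; see Gilmer--Livingston \cite{GL11}. By Theorem~\ref{thm:main}, no computable criterion answers the locally flat version of Problem~\ref{prob}.

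There are several recent undecidability theorems in dimension four. Gordon \cite{Gordon} showed that the unknotting problem for surfaces in $\#_7(S^2\times S^2)$ is unsolvable, and MacManus--Vankov \cite{MV} showed that $S^4$ is topologically unrecognizable. There the input is $4$-dimensional, and the difficulty lies in its fundamental group. In Theorem~\ref{thm:main} the input is a classical knot, whose group has solvable word problem. We therefore have to force a complicated group to appear in \emph{every} surface with the given invariants. The same examples give a statement about $3$-manifolds.

\begin{thm}\label{thm:fill}
There is no algorithm which, given an oriented $\Z/2$-homology $3$-sphere $Y$ and an integer $h$, decides whether $Y$ bounds a negative definite topological $4$-manifold $W$ with $H_1(W;\Z/2)=0$ and $b_2(W)\le h$.
\end{thm}

Both theorems rest on one obstruction, Theorem~\ref{thm:count}. It shows that certain nonabelian unitary representations of $\pi_1(Y)$ extend over every such $W$, and it bounds their $\rho$-invariants. From a word $w$ in a finitely presented group we build a knot $K_w$. If $w$ is trivial, a theorem of Freedman produces an $(h,e)$-surface for $K_w$. If $w$ survives in a finite quotient, that quotient produces representations which violate the bound.

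Our surfaces are only locally flat. Also, we prescribe $e$ in order to make the double branched cover definite. So we do not answer the following.

\begin{question}
Does Theorem~\ref{thm:main} hold for smooth surfaces? Is the topological nonorientable $4$-genus computable? Does Theorem~\ref{thm:fill} hold with $h=0$?
\end{question}

\subsection*{A history of the obstruction}
Casson and Gordon \cite{CG} bound twisted signatures of a branched cover $W$ by controlling the Betti numbers of its finite covers. For slice disks the control comes from the infinite cyclic cover. A nonorientable surface has no such cover, and $H_1(W)$ may have any amount of odd torsion that is invisible from the boundary. Gilmer and Livingston \cite{GL11} carried out the method for nonorientable \emph{ribbon} surfaces, where this torsion does not arise. For smooth rational homology cobordisms, Fintushel--Stern \cite{FS}, Mati\'c \cite{Matic} and Ruberman \cite{Rub} obtained signature bounds by counting reducible instantons.

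We use a finite-dimensional analogue of the instanton argument, which needs no smooth structure. It is modeled on the fact that an instanton of charge zero is flat. The idea of discarding a definite part of an isotropic obstruction map is due to Borisov--Joyce \cite{BJ}, in the setting of Calabi--Yau fourfolds; see also Oh--Thomas \cite{OT}. Extending unitary representations by a degree argument goes back to Gerstenhaber--Rothaus \cite{GR}.

\subsection*{Conventions}\leavevmode
\begin{enumerate}
\item Surfaces and manifolds are compact and connected. Manifolds of dimension $3$ and $4$ are oriented.
\item Representations are finite-dimensional and unitary, and we identify them with local systems. A \emph{character} is a representation of rank one. Paths of representations are piecewise smooth. We write $[x,y]=xyx^{-1}y^{-1}$.
\item To \emph{infect} a $3$-manifold $Y$ along a framed curve $\eta$ by a knot $J$ is to replace a tubular neighborhood of $\eta$ with the exterior of $J$, exchanging meridian and longitude. The result has a standard degree one map to $Y$, which is an integral homology equivalence. We use this map to pull back representations.
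\item If $W$ is the double cover of $B^4$ branched over an $(h,e)$-surface for $K$, then
\begin{equation}\label{eq:cover}
H_1(W;\Z/2)=0,\qquad b_2(W)=h,\qquad \sigma(W)=\sigma(K)-e/2.
\end{equation}
See \cite{Massey,GL78,GL11}. For locally flat surfaces the last formula uses the $G$-signature theorem of \cite[Section 14B]{Wall}.
\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:construction} builds the knots $K_w$. Section~\ref{sec:proofs} decides when they have $(h,e)$-surfaces and deduces Theorems~\ref{thm:main} and~\ref{thm:fill}. It ends with the proof of the obstruction.

\section{The construction}\label{sec:construction}

Fix a finitely presented group $Q=\langle a_1,\dots,a_p\mid r_1,\dots,r_q\rangle$, and let $w$ be a word in the $a_i$. We construct a ribbon surface $F$ that depends only on $Q$. The knot $K_w$ will be a satellite with pattern $\partial F$.

\subsection{The group $H$}
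We begin with a variant of Mihailova's construction \cite{Mih}. Let $H$ be the group with generating set $\mathcal C=\{a_1,\dots,a_p,b_1,\dots,b_p,\tau,g\}$ and relators
\[
[a_i,b_j],\qquad [\tau,a_ib_i],\qquad [\tau,r_j]\qquad\text{for all } i,j.
\]
Put $u_w=[\tau,w]$ and $v_w=[u_w,g]$. Every generator has exponent sum zero in $v_w$ and in each relator.

Call a path of unitary operators, indexed by $s\in[0,1]$, \emph{lopsided} if the eigenvalues at time $s$ are
\begin{equation}\label{eq:spectrum}
e^{i\theta(s)},\ e^{-i\theta(s)/2},\ e^{-i\theta(s)/2},\ 1,\dots,1,
\qquad\text{where } 0\le\theta(s)\le\theta(1)=\pi/5 .
\end{equation}

\begin{lem}\label{lem:H}
\leavevmode
\begin{enumerate}
\item If $w=1$ in $Q$, then $u_w=1$ in $H$.
\item If $w\ne1$ in a finite quotient of $Q$, then there is a path $\beta_s$ of representations of $H$ such that $\beta_0$ is trivial and $\beta_s(v_w)$ is lopsided.
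\end{enumerate}
\end{lem}

\begin{proof}
(1) On the subgroup generated by the $a_j$, conjugation by $a_ib_i$ agrees with conjugation by $a_i$. So $\tau$ commutes with every conjugate of $r_j$ by a word in the $a_i$, and hence with $w$.

(2) Let $Q_0$ be the finite quotient. Let $V=\ell^2(Q_0)\oplus\C\epsilon$, with orthonormal basis $\epsilon$ and $\delta_z$ for $z\in Q_0$. We move the generators in three stages, starting from the identity.

First move the $a_i$ and $b_i$ until $a_i\delta_z=\delta_{a_iz}$ and $b_i\delta_z=\delta_{za_i^{-1}}$, keeping $\epsilon$ fixed. We can maintain the relations $[a_i,b_j]=1$, because $\ell^2(Q_0)$ is a sum of tensor products $\pi\otimes\bar\pi$ in which the $a_i$ act on the first factor and the $b_j$ on the second.

Now each $a_ib_i$ and each $r_j$ fixes both $\delta_1$ and $\epsilon$. So we may move $\tau$, within the unitary group of the plane they span, until it exchanges $\delta_1$ and $\epsilon$. So far $g=1$, and therefore $v_w=1$.

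At this point $u_w$ cyclically permutes $\delta_1,\delta_w,\epsilon$. Let $g$ act diagonally on these three vectors and fix the other basis vectors. Then $v_w$ acts diagonally on them by the three cyclic ratios of the entries of $g$. These can be any unit complex numbers with product one, so we can move $g$ to obtain \eqref{eq:spectrum}.
\end{proof}

\subsection{A ribbon surface}
Let $d=2|\mathcal C|$. Take $d+1$ trivial disks in $B^4$, with meridians $t_0,\dots,t_d$. Put $x_i=t_0t_i$ for $1\le i\le d$. Divide these elements into pairs $x_c,x_c'$ indexed by $c\in\mathcal C$, and set $y_c=x_c'x_c^{-1}$. For a word $u$ in $\mathcal C$, write $u(y)$ for the result of substituting $y_c$ for each $c$.

Attaching a band to the disks adds a relation $t_j=z\,t_i^{\pm1}z^{-1}$ to the fundamental group of the complement. The word $z$ is arbitrary and depends only on the homotopy class of the core of the band. A half-twist changes the sign. We attach the following bands, in order.
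\begin{enumerate}
\item For $1\le i\le d$, a band giving $t_i=(t_0t_i)t_0(t_0t_i)^{-1}$. The surface is now a disk.
\item A small half-twisted band, giving $t_0=t_0^{-1}$. Now $t_i^2=1$ for all $i$.
\item For $0\le i\le d$ and each relator $r$ of $H$, a band giving $[t_i,r(y)]=1$. We add a half-twist when needed to keep the boundary connected.
\end{enumerate}
The result is a nonorientable ribbon surface $F$ bounded by a knot $R$. Let $h=b_1(F)$, so that there are $d+h$ bands. The group of $F$ is
\[
\Gamma=\big\langle t_0,\dots,t_d\ \big|\ t_i^2,\ (t_0t_i)^3,\ [t_i,r(y)]\big\rangle .
\]

Let $N$ be the double cover of $B^4$ branched over $F$, and let $Y=\partial N$. The manifold $N$ has $d$ one-handles and one $2$-handle for each band, attached along the preimage of its core \cite{Mon}. The group $G=\pi_1(N)$ is the index two subgroup of $\Gamma$ generated by the $x_i$. It is a quotient of $G_0=\langle x_1,\dots,x_d\mid x_i^3\rangle$. Conjugation by $t_0$ inverts each $x_i$; we denote it by $z\mapsto\bar z$. Since each $r(y)$ lies in $[G_0,G_0]$, we have $H_1(N)\cong(\Z/3)^d$.

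\begin{lem}\label{lem:G}
\leavevmode
\begin{enumerate}
\item If $w=1$ in $Q$, then $v_w(y)=1$ in $\Gamma$.
\item If $w\neq1$ in a finite quotient of $Q$, then there is a path $\alpha_s$ of representations of $G$ such that $\alpha_0$ is a sum of characters and $\alpha_s(v_w(y))=\alpha_s(v_w(\bar y))$ is lopsided.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $r(y)$ is central in $\Gamma$. By Lemma~\ref{lem:H}, so is $u_w(y)$. Hence $v_w(y)=1$.

(2) Let $\beta_s$, acting on $V$, be given by Lemma~\ref{lem:H}. Form $V\oplus\bigoplus_{c\in\mathcal C}(V_c^1\oplus V_c^2)$, where every summand is a copy of $V$. Let $S_c$ be the cyclic permutation $V\to V_c^1\to V_c^2\to V$, and let $D_c$ act by $\beta_s(c)$ on $V$. Both act by the identity on the remaining summands. Represent $G_0$ by
\[
x_c\mapsto S_c,\qquad x_c'\mapsto D_cS_cD_c^{-1}.
\]
Then $y_c$ acts by $\beta_s(c)$ on $V$, by $\beta_s(c)^{-1}$ on $V_c^1$, and trivially elsewhere. The same holds for $\bar y_c=x_c'^{-1}x_c$, with $V_c^2$ in place of $V_c^1$. So if all exponent sums of a word $u$ vanish, then both $u(y)$ and $u(\bar y)$ act by $\beta_s(u)\oplus1$. Applied to the relators of $H$, this shows that the representation descends to $G$. Applied to $v_w$, it gives a lopsided path.

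At $s=0$, both $x_c$ and $x_c'$ map to $S_c$. Precede this path by one in which $x_c=x_c'$ moves within its conjugacy class from a diagonal matrix to $S_c$. Every $y_c$ and $\bar y_c$ acts trivially along the added segment.
\end{proof}

\subsection{An index for flat bundles}
Let $M$ be a rational homology $3$-sphere and $E$ a representation of $\pi_1(M)$ of rank $n$. We normalize the Atiyah--Patodi--Singer invariant \cite{APS} so that
\[
\rho(M,E)=\sigma(W;E)-n\,\sigma(W)
\]
whenever $E$ extends over a $4$-manifold $W$ with $\partial W=M$. This formula also holds for topological $W$. Indeed, $W$ becomes smoothable after connected sum with a closed simply connected manifold \cite[Section 8.6]{FQ}, and this does not change the right side.

\begin{defn}[Index]
The \emph{index} of $E$ is
\[
\iota(M,E)=\tfrac12\big(\dim H^0(M;E)-\dim H^1(M;E)-n-\rho(M,E)\big).
\]
\end{defn}

The index is additive under direct sum, is unchanged by complex conjugation, and vanishes on the trivial character.

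\begin{lem}\label{lem:index}
Let $W$ be negative definite, with $b_1(W)=0$ and $\partial W=M$, and let $E$ be a representation of $\pi_1(W)$. Put $h^i=\dim H^i(W,M;E)$, and let $b^-$ be the number of negative squares of the cup product form on $H^2(W,M;E)$. Then
\[
\iota(M,E)=h^1-h^2+b^- .
\]
\end{lem}

\begin{proof}
Write $h^2=b^++b^-+z$, where $z$ is the dimension of the radical, that is, of the kernel of $H^2(W,M;E)\to H^2(W;E)$. Put $m^i=\dim H^i(M;E)$. The exact sequence of the pair and Poincar\'e duality give
\[
h^4-m^0+h^1-h^3+m^1-z=0 .
\]
Also $-h^1+h^2-h^3+h^4=n\chi(W)$. Eliminating $h^4-h^3$ gives
\[
2(h^1-b^+-z)=m^0-m^1-n\chi(W)-\sigma(W;E).
\]
Since $\chi(W)+\sigma(W)=1$, the right side is $2\iota(M,E)$.
\end{proof}

For a unitary operator $T$, let $\nu(T)$ be the number of eigenvalues with real part less than $1/2$, counted with multiplicity. The next lemma is the usual satellite formula \cite{Lith,COT}.

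\begin{lem}\label{lem:infect}
One of the two trefoils, which we call $J$, has the following property. Let $M'$ be obtained by infecting $M$ along $\eta$ by $\#_kJ$. If neither of $e^{\pm i\pi/3}$ is an eigenvalue of $E(\eta)$, then
\[
\iota(M',E)=\iota(M,E)+k\,\nu(E(\eta)).
\]
\end{lem}

\begin{proof}
No eigenvalue of $E(\eta)$ is a root of the Alexander polynomial of $\#_kJ$. So $M'\to M$ is an isomorphism on cohomology with coefficients in $E$.

Let $Z$ be a $4$-manifold bounded by the zero-surgery on $\#_kJ$, with $\pi_1(Z)\cong\Z$ generated by the meridian. Glue $Z$ to $M\times[0,1]$ by identifying the surgery solid torus with a neighborhood of $\eta\times\{1\}$. This is a cobordism from $M$ to $M'$ over which $E$ extends. The solid torus is a homotopy retract of $Z$. So by Mayer--Vietoris, the cobordism has the same ordinary and twisted signatures as $Z$. It follows that $\rho$ changes by the sum of the Levine--Tristram signatures of $\#_kJ$ at the eigenvalues of $E(\eta)$, up to a universal sign. For one choice of trefoil the change is $-2k\,\nu(E(\eta))$.
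\end{proof}

\subsection{Adjusting the bands}
We may pass bands through each other, add full twists to them, and tie knots in them. None of these moves changes $\Gamma$ or $h$, and $R$ remains a knot.

\begin{lem}\label{lem:bands}
The surface $F$ can be chosen so that
\begin{enumerate}
\item $\dim H_1(Y;\Z/3)=2d+h$;
\item $N$ is negative definite, and $\iota(Y,E)=0$ for every representation $E$ of $G$;
\item $\iota(Y,\chi)>0$ for every character $\chi$ of $\pi_1(Y)$ of order three that does not factor through $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $H_1(N;\Z/3)$ has dimension $d$, the $2$-handles form a basis of $H_2(N;\Z/3)$. A full twist in a band changes the framing of its handle by $\pm2$. Passing one band through another changes two crossings between their attaching circles. The deck transformation exchanges these crossings and reverses both circles. So the crossings have the same sign, and the linking number changes by $\pm2$. Using these moves, we make the intersection form on $H_2(N;\Z/3)$ zero. The exact sequence of $(N,Y)$ then gives (1).

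(2) For a representation $E$ of $G$, the space $H_2(N;E)$ consists of the cellular cycles $\xi=(\xi_j)\in E^{d+h}$. The $2$-dimensional spine of $N$ meets a generic push-off in finitely many points. So the self-intersection of $\xi$ is a sum of terms $\pm\langle E(\gamma)\xi_i,\xi_j\rangle$, one for each point. It is therefore at most $C|\xi|^2$, where $C$ does not depend on $E$.

Add $3\ell$ full twists to every band, so that all framings decrease by $6\ell$. This preserves (1) and subtracts $6\ell|\xi|^2$ from the self-intersection. If $6\ell>C$, the form on $H_2(N;E)$ is negative definite for every $E$. Since $H^1(N,Y;E)\cong H_3(N;E)=0$, Lemma~\ref{lem:index} gives $\iota(Y,E)=0$.

(3) Tie $\#_kJ$ into every band, with zero framing. This ties local knots into the attaching circles and changes none of the forms above. It changes $Y$ by infection along two meridians of each attaching circle. A character factors through $G$ exactly when it is trivial on all these meridians. By Lemma~\ref{lem:infect}, the index of every other character of order three increases by at least $2k$. There are finitely many such characters, so (3) holds for large $k$.
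\end{proof}

We fix such an $F$, and let $e$ be its normal Euler number.

\subsection{The knots $K_w$}\label{sec:knots}
Since $F$ is ribbon, $\pi_1(S^3\setminus R)\to\Gamma$ is onto. Fix based loops in $S^3\setminus R$ that represent the $y_c$. Concatenate them according to $v_w$, and perturb the result to an embedded curve $\eta_w$. By changing crossings of $\eta_w$ with itself, we make it unknotted in $S^3$. The link $R\cup\eta_w$ has a diagram with $O(|w|^2)$ crossings, which can be written down in polynomial time.

Infecting $S^3$ by $J$ along the zero-framed curve $\eta_w$ gives $S^3$ again. Let $K_w$ be the image of $R$. The exponent sums of $v_w$ vanish, so $\eta_w$ has linking number zero with $R$. Hence $R$ has a Seifert surface that misses $\eta_w$. In particular, $K_w$ has the same Seifert framing and the same signature as $R$.

Let $Y_w$ be the double branched cover of $K_w$. It is obtained by infecting $Y$ by $J$ along both lifts of $\eta_w$. These lifts represent the conjugacy classes of $v_w(y)$ and $v_w(\bar y)$ in $G$.

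\begin{thm}[Knots that detect trivial words]\label{thm:knots}
\leavevmode
\begin{enumerate}
\item If $w=1$ in $Q$, then $K_w$ has an $(h,e)$-surface.
\item If $w\ne1$ in a finite quotient of $Q$, then $Y_w$ bounds no negative definite topological $4$-manifold $W$ with $H_1(W;\Z/2)=0$ and $b_2(W)\le h$.
\end{enumerate}
\end{thm}

\section{The proofs}\label{sec:proofs}

\subsection{Undecidability}
We use the following result of Kharlampovich, Myasnikov and Sapir.

\begin{thm}[\cite{KMS}]\label{thm:kms}
For every computable function $f$, there is a finitely presented residually finite group whose word problem cannot be solved in time $O(f)$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fill} assuming Theorem~\ref{thm:knots}]
Suppose that $K_w$ has an $(h,e)$-surface, with double branched cover $W$. By \eqref{eq:cover}, we have $H_1(W;\Z/2)=0$, $b_2(W)=h$, and
\[
\sigma(W)=\sigma(R)-e/2=\sigma(N)=-h.
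\]
So $W$ is negative definite. Now let $Q$ be residually finite. By Theorem~\ref{thm:knots}, the following are equivalent: $w=1$ in $Q$; the knot $K_w$ has an $(h,e)$-surface; the manifold $Y_w$ has a filling as in Theorem~\ref{thm:fill}.

Assume that either theorem is false. Precede the resulting algorithm by one that produces $K_w$, or $Y_w$, from a diagram of $R\cup\eta_w$. The running time of the composite is bounded by a nondecreasing computable function $T$ of the input size, and $T$ does not depend on $Q$. For fixed $Q$, the input has size at most $|w|^3$ once $w$ is long enough. Hence every finitely presented residually finite group has word problem solvable in time $O(T(|w|^3)+2^{|w|})$. This contradicts Theorem~\ref{thm:kms}.
\end{proof}

\subsection{Trivial words give surfaces}
The argument here is that of Cochran--Friedl--Teichner \cite{CFT}, with $F$ in place of a slice disk. It uses Freedman's theorem that every untwisted Whitehead double of a boundary link is topologically slice \cite{Fr85}.

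\begin{proof}[Proof of Theorem~\ref{thm:knots}(1)]
By Lemma~\ref{lem:G}, the curve $\eta=\eta_w$ bounds a generically immersed disk in $B^4\setminus F$, say with $m$ double points. A regular neighborhood $P$ of this disk is a kinky handle, and its standard framing is the zero framing of $\eta$. In the standard diagram \cite[Section 2]{Fr82}, $\partial P$ is the zero-surgery on the Whitehead doubles of $m$ parallel meridians of an unknot, and that unknot is $\eta$. Let $\Phi$ be the exterior of $\eta$ in $\partial P$. It is the frontier of $P$ in $B^4$.

Infecting $\partial P$ along $\eta$ by $J$ gives the zero-surgery on an untwisted Whitehead double of $m$ zero-framed parallel copies of $J$. These copies form a boundary link, so the double is topologically slice. Let $P'$ be the exterior of the slice disks, and put
\[
B=\overline{B^4\setminus P}\ \cup_\Phi\ P' .
\]
Then $F\subset B$ and $(\partial B,\partial F)=(S^3,K_w)$.

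Both $P$ and $P'$ have the homology of a wedge of $m$ circles, and they receive the same map from $H_*(\Phi)$. So $B$ is a homology ball. The group $\pi_1(B^4\setminus P)$ is normally generated by a meridian of $\eta$. This curve lies in $\partial B=S^3$, so that group has trivial image in $\pi_1(B)$. The group $\pi_1(P')$ is normally generated by curves in $\Phi$, so it also has trivial image. Thus $B$ is contractible, and hence homeomorphic to $B^4$ rel boundary \cite{Fr82}. Neither the normal bundle of $F$ nor the Seifert framing of its boundary has changed. So $F$ is an $(h,e)$-surface for $K_w$.
\end{proof}

\subsection{Nontrivial words are obstructed}
We now state the obstruction.

\begin{defn}[Accessible representation]
Let $M=\partial W$ be a rational homology sphere. A representation $\alpha$ of $\pi_1(M)$ is \emph{accessible} if there is a path $\alpha_s$ of representations of $\pi_1(M)$ such that $\alpha_0$ is a sum of characters that extend over $W$, $\alpha_1=\alpha$, and $\iota(M,\End\alpha_s)=0$ for all $s$.
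\end{defn}

In particular, every character that extends over $W$ is accessible.

\begin{thm}[Main obstruction]\label{thm:count}
Let $W$ be a negative definite topological $4$-manifold with $H_1(W;\Z/2)=0$, whose boundary $M$ is a rational homology sphere. Then every accessible representation extends over $W$, and any two accessible representations $\alpha',\alpha''$ satisfy
\[
\iota(M,\Hom(\alpha',\alpha''))\le0 .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:knots}(2) assuming Theorem~\ref{thm:count}]
Suppose that $W$ exists. We first show that every character of $G$, pulled back to $Y_w$, extends over $W$.

Let $L$ be the kernel of $H_1(Y_w)\to H_1(W)$. A character extends over $W$ exactly when it vanishes on $L$. So the extendable characters with $\chi^3=1$ form a $\Z/3$-vector space $\Lambda$, whose dimension is the $3$-rank of $H_1(Y_w)/L$.

By duality, $L$ is the image of $H^2(W)\to H^2(Y_w)$. Let $L_0\subset L$ be the image of the torsion subgroup. Then $L/L_0$ has at most $h$ generators. The Bockstein identifies $L_0$ with the image of $H^1(W;\Q/\Z)\to H^1(Y_w;\Q/\Z)$, which is the dual of $H_1(Y_w)/L$. Adding $3$-ranks along $L_0\subset L\subset H_1(Y_w)$ and using Lemma~\ref{lem:bands}(1), we obtain
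\[
2d+h\le 2\dim\Lambda+h .
\]

If $\chi\in\Lambda$, then Lemma~\ref{lem:infect} and Theorem~\ref{thm:count} give $\iota(Y,\chi)\le\iota(Y_w,\chi)\le0$. So $\chi$ factors through $G$, by Lemma~\ref{lem:bands}(3). Since $H_1(G)\cong(\Z/3)^d$ and $\dim\Lambda\ge d$, the space $\Lambda$ is the whole character group of $G$.

Now pull back to $Y_w$ the path $\alpha_s$ of Lemma~\ref{lem:G}(2). By \eqref{eq:spectrum}, the eigenvalues of $\End\alpha_s$ on either lift of $\eta_w$ have arguments of absolute value at most $3\pi/10<\pi/3$. Lemmas~\ref{lem:infect} and~\ref{lem:bands}(2) give $\iota(Y_w,\End\alpha_s)=0$. So $\alpha_1$ is accessible, and so is its complex conjugate $\alpha_1^*$.

On either lift of $\eta_w$, the representation $\Hom(\alpha_1^*,\alpha_1)=\alpha_1\otimes\alpha_1$ has one eigenvalue of argument $2\pi/5>\pi/3$. Its other eigenvalues have arguments of absolute value at most $\pi/5$. The same two lemmas give
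\[
\iota(Y_w,\Hom(\alpha_1^*,\alpha_1))=2,
\]
which contradicts Theorem~\ref{thm:count}.
\end{proof}

\subsection{Counting flat connections}
It remains to prove Theorem~\ref{thm:count}. We first set up lattice connections and prove one lemma about them.

Choose a finite simplicial pair $(X,M)$ homotopy equivalent to $(W,M)$ rel $M$, and order its vertices. Choose a simplicial $4$-chain $\zeta$ that represents the relative fundamental class. Choose a maximal tree in $M$, and extend it to a maximal tree in $X$.

A \emph{connection} $A$ assigns $A_{uv}\in U(n)$ to each oriented edge, with $A_{vu}=A_{uv}^{-1}$ and with $A_{uv}=1$ on the tree. We set $A_{uu}=1$. The connection is \emph{flat} if $A_{uv}A_{vz}A_{zu}=1$ on every triangle $uvz$. Flat connections are the same as homomorphisms $\pi_1(X)\to U(n)$.

A representation $\alpha$ of $\pi_1(M)$ prescribes $A$ on the edges of $M$. The values on the remaining edges outside the tree range over a closed manifold $\mathcal A$, a product of copies of $U(n)$. For a path $\alpha_s$, we regard each point of $\mathcal A\times[0,1]$ as a connection on $X$. Let $\mathcal R\subset\mathcal A\times[0,1]$ be the compact set of flat connections.

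Let $C^k$ be the space of $k$-cochains of $(X,M)$ with values in $\mathfrak u(n)$. We use the inner product $\langle a,b\rangle=-\tr(ab)$. Note that $\dim\mathcal A=\dim C^1-\dim C^0$. For any connection $A$, define
\begin{align*}
(d_Af)(v_0\cdots v_{k+1})&=A_{v_0v_1}f(v_1\cdots v_{k+1})A_{v_0v_1}^{-1}+\sum_{i\ge1}(-1)^if(v_0\cdots\widehat{v_i}\cdots v_{k+1}),\\
B_A(f)&=\sum\zeta(v_0\cdots v_4)\,\big\langle f(v_0v_1v_2),\,A_{v_0v_2}f(v_2v_3v_4)A_{v_0v_2}^{-1}\big\rangle\qquad(f\in C^2).
\end{align*}
If $A$ is flat, then $d_A$ computes the cohomology of $(W,M)$ with coefficients in the adjoint representation, and on cocycles $B_A$ is the cup square. For $A$ near $\mathcal R$, define the curvature $F_A\in C^2$ by
\[
F_A(uvz)=\log(A_{uv}A_{vz}A_{zu}).
\]

\begin{lem}[Small curvature is isotropic]\label{lem:isotropic}
Let $A_i\in\mathcal A\times[0,1]$ be nonflat connections that converge to $A\in\mathcal R$, and suppose that $F_{A_i}/|F_{A_i}|\to f$. Then $d_Af=0$ and $B_A(f)=0$.
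\end{lem}

\begin{proof}
Consider a connection $A'$ near $A$, and put $\varepsilon=|F_{A'}|$. On a simplex with first vertex $v_0$, change the bases at the other vertices so that $A'_{v_0v}=1$. Then $A'_{uv}=\exp(a_{uv})$ with $a=O(\varepsilon)$. If $\delta$ is the untwisted coboundary, then
\[
F_{A'}=\delta a+O(\varepsilon^2),\qquad d_{A'}=\delta+O(\varepsilon).
\]
Hence $d_{A'}F_{A'}=O(\varepsilon^2)$, and so $d_Af=0$.

For the second claim we turn $A'$ into a bundle with connection, as in the theory of almost flat bundles \cite{CGM}. Let $\phi_v$ be the barycentric coordinates, rescaled so that $\sum_v\phi_v^2=1$, and put $\lambda_v=\phi_v^2$. At each point of $X$, consider the hermitian block matrix $(\phi_u\phi_vA'_{uv})_{u,v}$. It is a projection of rank $n$ when $A'$ is flat. In general, its eigenspaces for the eigenvalues near $1$ form a rank $n$ subbundle of a trivial bundle. This subbundle is smooth on each simplex. Let $\Omega_{A'}$ be the curvature of its induced connection. It vanishes on every simplex on which $A'$ is flat.

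In the bases above, the subbundle has a unitary frame $\Psi$ with blocks
\[
\Psi_u=\phi_u\Big(1+\sum_v\lambda_va_{uv}\Big)+O(\varepsilon^2).
\]
The estimate also holds for derivatives, since the frame can be chosen to depend smoothly on the point and on $a$. The connection form is therefore
\[
\Psi^*d\Psi=\sum_{u,v}a_{uv}\lambda_u\,d\lambda_v+O(\varepsilon^2)=\omega(a)+O(\varepsilon^2),
\]
where $\omega$ is Whitney's chain map from cochains to forms for the partition of unity $\lambda_v$. So $\Omega_{A'}=\omega(F_{A'})+O(\varepsilon^2)$. Whitney's map induces the de Rham isomorphism, which carries cup products to wedge products. Thus
\begin{equation}\label{eq:limit}
|F_{A_i}|^{-2}\int_\zeta\tr(\Omega_{A_i}\wedge\Omega_{A_i})\ \longrightarrow\ \int_\zeta\tr\big(\omega(f)\wedge\omega(f)\big)=-B_A(f).
\end{equation}

Join $A_i$ to $A$ by a short path in $\mathcal A\times[0,1]$. This gives a bundle with connection over $X\times I$. Its curvature $\Omega$ vanishes on each slice $M\times\{t\}$, so $\tr(\Omega\wedge\Omega)=0$ on $M\times I$. By Stokes' theorem on $\zeta\times I$, the integral on the left of \eqref{eq:limit} equals the corresponding integral for $A$, which is zero. So $B_A(f)=0$.
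\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The proof has four steps.

\medskip
\noindent\textbf{Step 1} (Write $\mathcal R$ as the zero set of a section)\textbf{.}
Let $\alpha_s$ be a path, possibly constant, along which $\iota(M,\End\alpha_s)$ has a constant value $\iota$. Define a quadratic form on $C^2\oplus C^3$ by
\[
q_A(f,\xi)=B_A(f)+2\langle d_Af,\xi\rangle .
\]
Suppose that $A$ is flat, and let $Z^2\subset C^2$ be the space of cocycles. The subspace $0\oplus d_AC^2$ is isotropic and pairs nondegenerately with $C^2/Z^2$. Its orthogonal complement is $Z^2\oplus C^3$. So the number of negative eigenvalues of $q_A$ is
\[
k=\dim C^2-\dim Z^2+b^- .
\]
Here $b^-$ and the $h^i$ below refer to the adjoint representation of $A$. Its complexification restricts to $\End\alpha_s$ on $M$. Since $h^0=0$, we have $\dim\mathcal A=\dim Z^2-h^2+h^1$. Lemma~\ref{lem:index} now gives
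\begin{equation}\label{eq:vdim}
\dim\mathcal A-(\dim C^2-k)=h^1-h^2+b^-=\iota .
\end{equation}

In particular, $k$ is constant on the compact set $\mathcal R$. So there is $c>0$ such that $q_A$ has no eigenvalue in $[-2c,0)$ for $A\in\mathcal R$. Over a neighborhood of $\mathcal R$, the eigenspaces of $q_A$ with eigenvalue less than $-c$ then form a bundle of rank $k$. This bundle projects injectively to $C^2$, because $q_A(0,\xi)=0$. Let $\mathcal K_A\subset C^2$ be the image, and consider the section
\[
\kappa(A)=F_A \bmod \mathcal K_A
\]
of the bundle $C^2/\mathcal K$. Its germ along $\mathcal R$ does not depend on $c$.

We claim that the zero set of $\kappa$ is exactly $\mathcal R$, once the neighborhood is small enough. Otherwise there are nonflat $A_i\to A\in\mathcal R$ with $F_{A_i}\in\mathcal K_{A_i}$. Pass to a subsequence so that $F_{A_i}/|F_{A_i}|$ converges to a unit vector $f\in\mathcal K_A$. By the definition of $\mathcal K_A$, there is $\xi$ with $q_A(f,\xi)<0$. But Lemma~\ref{lem:isotropic} gives $q_A(f,\xi)=0$. This proves the claim.

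\medskip
\noindent\textbf{Step 2} (Define a count and evaluate it on characters)\textbf{.}
Suppose that $\iota(M,\End\alpha)=0$. By \eqref{eq:vdim}, $\kappa$ is a section of a bundle of rank $\dim\mathcal A$ over an open subset of $\mathcal A$, and its zero set is compact. Let $\mathfrak n(\alpha)\in\Z/2$ be the number of zeros of a small, compactly supported, transverse perturbation. If $\alpha$ does not extend over $W$, then $\mathfrak n(\alpha)=0$. By Step~1 and the usual cobordism argument, $\mathfrak n$ is constant along every path with $\iota(M,\End\alpha_s)=0$.

Let $\chi$ be a character that extends over $W$. Its extensions are in bijection with the characters of $H_1(W,M)$. This group is a quotient of $H_1(W)$, so its order is finite and odd. At each extension, the derivative of $A\mapsto F_A$ maps the tangent space of $\mathcal A$ injectively to the coboundaries, since $H^1(W,M;\mathbb R)=0$. The space $\mathcal K_A$ contains no nonzero coboundary, since $q_A(f,\xi)=0$ when $f$ is a coboundary. So $\kappa$ is already transverse, and
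\begin{equation}\label{eq:char}
\mathfrak n(\chi)=1 .
\end{equation}

\medskip
\noindent\textbf{Step 3} (Direct sums)\textbf{.}
Suppose that $\End\alpha'$ and $\End\alpha''$ have index zero, and put $j=\iota(M,\Hom(\alpha',\alpha''))$. We show that
\begin{equation}\label{eq:sum}
\mathfrak n(\alpha')\,\mathfrak n(\alpha'')=
\begin{cases}
\mathfrak n(\alpha'\oplus\alpha'')&\text{if } j=0,\\
0&\text{if } j>0.
\end{cases}
\end{equation}

Apply Step~1 to $\alpha'\oplus\alpha''$, for which $\iota=2j$. If there are no flat connections, both sides of \eqref{eq:sum} vanish. Otherwise $2j$ is an integer by \eqref{eq:vdim}. Conjugation by $1\oplus(-1)$ is an involution of $\mathcal A$ and of the $C^k$, and $\kappa$ is equivariant. The fixed set in $\mathcal A$ is the product $\mathcal A'\times\mathcal A''$ of the spaces for $\alpha'$ and $\alpha''$. There $q_A$ is the orthogonal sum of the forms for the two diagonal blocks and a form for the off-diagonal block. So over the fixed set, $\kappa$ is the section $\kappa'\times\kappa''$ of the invariant part of $C^2/\mathcal K$.

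We perturb $\kappa$ equivariantly. First make $\kappa'\times\kappa''$ transverse on the fixed set. It then has $\mathfrak n(\alpha')\mathfrak n(\alpha'')$ zeros modulo $2$. At each of them, the dimension of the normal space to the fixed set exceeds the rank of the anti-invariant part of the bundle by $2j\ge0$. So adding a small term that is linear in the normal directions makes the full derivative surjective there. The remaining zeros lie where the involution is free, and there we perturb on the quotient.

The zero set is now a closed $2j$-manifold with an involution. Its fixed points are isolated, and their number is $\mathfrak n(\alpha')\mathfrak n(\alpha'')$ modulo $2$. If $j=0$, the other zeros come in pairs, which proves the first case of \eqref{eq:sum}. If $j>0$, the number of fixed points is even \cite{CF}. Indeed, remove invariant balls around them and take the quotient. Its boundary has one copy of $\mathbb{RP}^{2j-1}$ for each fixed point. The class of the double cover, raised to the power $2j-1$, is nonzero on each copy and vanishes on the whole boundary. This proves the second case.

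\medskip
\noindent\textbf{Step 4} (Accessible representations)\textbf{.}
Let $\alpha$ be accessible, by a path that starts at $\alpha_0=\chi_1\oplus\dots\oplus\chi_n$. By \eqref{eq:char} and \eqref{eq:sum}, each $\iota(M,\Hom(\chi_a,\chi_b))$ is at most zero. Their sum is $\iota(M,\End\alpha_0)=0$, so they all vanish. Induction using \eqref{eq:sum} gives $\mathfrak n(\alpha_0)=1$. By Step~2 we have $\mathfrak n(\alpha)=1$, and in particular $\alpha$ extends over $W$.

Finally, if $\alpha'$ and $\alpha''$ are accessible, then $\mathfrak n(\alpha')\mathfrak n(\alpha'')=1$. So \eqref{eq:sum} rules out $\iota(M,\Hom(\alpha',\alpha''))>0$.
\end{proof}

\end{document}
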